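\documentclass[a4paper,oneside,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{conjecture}{Conjecture}
\newcommand{\g}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\I}{{\rm i}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\En}{\mathcal{E}}
\newenvironment{proof}[1][\relax]%
  {\paragraph{Proof\ifx#1\relax\else~of #1\fi}}%
  {~\hfill$\square$\par\bigskip}

\title{Self-avoiding walk on the Manhattan lattice converges to SLE(8) at large fugacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the self-avoiding walk on the Manhattan lattice, weighted by $x$ to the power of its length, converges to chordal SLE(8) for every sufficiently large $x$. Such a conformally invariant limit is conjectured for the whole supercritical phase, and was known at $x=\infty$, where the model is exactly solvable. We write the walk as the contour of a uniform spanning tree in the random environment formed by the vertices it misses. A coupling shows that this environment has a unique bulk law, and its harmonic functions then satisfy the Cauchy--Riemann equations in the limit.
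\end{abstract}

\section{Introduction}

Consider the self-avoiding walks $\g$ joining two boundary points of a planar lattice domain, and give each the weight $x^{\ell(\g)}$, where $\ell(\g)$ is the number of vertices visited. The behaviour of the walk changes at $x_c=1/\mu$, the inverse of the connective constant. H.~Duminil-Copin and S.~Smirnov \cite{DCS} computed $x_c$ for the hexagonal lattice, using an observable designed to establish conformal invariance. The scaling limit should be SLE(8/3) at $x_c$ \cite{LSW2} and SLE(8) for every $x>x_c$. The second conjecture is due to Smirnov, see \cite{Smi} and \cite[Conjecture 11]{DKY}. It is the geometric form of the predictions of B.~Duplantier and H.~Saleur \cite{DS} for dense polymers.

To our knowledge, neither limit has been established at a finite value of $x$ for the self-avoiding walk on a periodic lattice. At $x_c$ on the hexagonal lattice, the weight of bridges decays polynomially \cite{KP}, and the preprints \cite{OA1,OA2} obtain the bridge exponent $1/4$ and the diameter exponent $3/4$. Above $x_c$, H.~Duminil-Copin, G.~Kozma and A.~Yadin \cite{DKY} showed that the walk becomes space-filling. The solved case is $x=\infty$ on the Manhattan lattice. There the walk is Hamiltonian, it is the contour of a uniform spanning tree \cite{Kas,DD}, and G.~Lawler, O.~Schramm and W.~Werner \cite{LSW} proved that it converges to SLE(8). We prove the conjecture on this lattice for a half-line of finite fugacities, where no exact solution is known.

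Call the points of $\Z^2$ \emph{primal} and those of $\Z^2+\frac{1+\I}2$ \emph{dual}. A \emph{corner} is the midpoint of a segment joining a primal vertex to one of its four nearest dual vertices. The corners form a square lattice. Orienting its edges counterclockwise around primal vertices and clockwise around dual ones gives the \emph{Manhattan lattice}, whose rows and columns alternate in direction. Walks follow the orientation.

We scale these lattices by $\delta$. Let $\alpha_\delta$ be a simple primal path and $\beta_\delta$ a simple dual path, whose starting points share a corner $a_\delta$ and whose ends share a corner $b_\delta$. With the two segments through $a_\delta$ and $b_\delta$, they are assumed to bound a Jordan domain $\Omega_\delta$, with $\alpha_\delta$ on the left when going from $a_\delta$ to $b_\delta$. We assume that $\alpha_\delta$ and $\beta_\delta$ converge uniformly to the two boundary arcs $\alpha,\beta$ of a Jordan domain $\Omega$ between distinct points $a,b$. We also assume that, for some $K$ independent of $\delta$,
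\begin{equation}\label{ahlfors}
\text{any }z,z'\in\partial\Omega_\delta\text{ bound an arc of $\partial\Omega_\delta$ of diameter at most }K|z-z'|.
\end{equation}
Every Lipschitz domain can be approximated in this way. Let $\g_\delta$ be the random self-avoiding walk from $a_\delta$ to $b_\delta$ in $\Omega_\delta$, with probability proportional to $x^{\ell(\g)}$.

\begin{theorem}\label{main}
There exists $x_1<\infty$ such that for every $x\ge x_1$, the walk $\g_\delta$ converges in law as $\delta\to0$ to the chordal {\rm SLE(8)} in $\Omega$ from $a$ to $b$, in the topology of uniform convergence up to reparametrization.

Moreover, there exists $\theta=\theta(x)>0$ such that, if each step takes time $\delta^2/\theta$, then $\g_\delta$ converges in law in the uniform topology to {\rm SLE(8)} parametrized by area.
\end{theorem}

The theorem falls short of the full conjecture: it does not cover the hexagonal lattice, nor values of $x$ close to $x_c$.

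For finite $x$ the walk misses a positive fraction of the vertices. We treat the missed vertices as a random environment. Loop-erased walks and random walks in a prescribed planar environment were studied in \cite{YY,GMS}. Here the law of the environment is biased by its number of spanning trees, so it has long-range interactions and depends on the domain. Related problems for interacting dimers have been treated by renormalization \cite{GMT}. We use a coupling instead.

The paper is organized as follows. Section 2 introduces the environment and identifies its bulk law. Section 3 deals with harmonic functions in the environment. Section 4 contains the proof of Theorem~\ref{main}, and Section 5 discusses what remains open. We set $y=x^{-4}$, write $B(z,r)$ for a Euclidean disc, and let $C,c$ denote positive constants that may change from line to line.

\section{The environment of twigs}

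Let $V$ and $V^*$ be the primal and dual vertices inside $\Omega_\delta$. Let $G$ be the graph of primal edges inside $\Omega_\delta$, with $\alpha_\delta$ wired. Its dual $G^*$ has $\beta_\delta$ wired. A spanning tree $T$ of $G$ has a dual tree $T^*$, and the \emph{Peano curve} $\hat\g$ runs between the two. This is a bijection between spanning trees and walks visiting all the corners \cite{Kas,LSW}.

\begin{definition}
A \emph{twig} $\tau$ consists of a connected set $S\subset V$, a spanning tree of $S$, and one edge of $G$ leaving $S$, called the stem. The same object in $G^*$ is also called a twig. Its size is $|\tau|=|S|$ and its weight is
$$w(\tau)=y^{|S|}/N(S),$$
where $N(S)$ is the number of twigs with vertex set $S$. A tree $T$ \emph{carries} $\tau$ if the edges of $T$ (or of $T^*$) with an endpoint in $S$ are exactly those of $\tau$. Two twigs are \emph{compatible} if their vertex sets are at distance greater than $\delta$.
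\end{definition}

If $T$ carries $\tau$, then $\hat\g$ visits the $4|\tau|$ corners of $\tau$ consecutively. To \emph{trim} $\tau$ is to replace this detour by the single step crossing the stem.

\begin{lemma}\label{twigs}
Choose a set $\om$ of compatible twigs and a spanning tree $T$ carrying all of them, with probability proportional to $\prod_{\tau\in\om}w(\tau)$. Trimming the twigs of $\om$ from $\hat\g$ gives a walk with the law of $\g_\delta$.
\end{lemma}

\begin{proof}
Given a walk $\g$, call \emph{defects} the primal vertices on its right and the dual vertices on its left. The segment through a corner, from the primal vertex $v$ to the dual vertex $f$, meets $\g$ only if the corner is visited, and then $\g$ crosses it with $v$ on its left. Hence a corner is missed exactly when one of $v,f$ is a defect, and they cannot both be defects. The connected components of defects are therefore at mutual distance greater than $\delta$, and $x^{\ell(\g)}$ is proportional to $y^{\#\text{defects}}$.

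Choose a twig on each component. At the base of a stem, the two corners adjacent to the stem are visited, while the two at its other end are not. So $\g$ uses the step crossing the stem. Replacing these steps by the contours of the twigs gives a Peano curve whose tree carries them. Trimming is the inverse operation. Thus $\g$ arises from exactly $\prod N(S)$ pairs $(\om,T)$, of total weight $y^{\#\text{defects}}$.
\end{proof}

We call $\om$ the \emph{environment}. Set $\cc(e)=\infty$ if the twigs force the primal edge $e$ to be in $T$, $\cc(e)=0$ if they force it to be absent, and $\cc(e)=1$ otherwise. Edges with $\cc\ne1$ are \emph{frozen}. Given $\om$, the tree $T$ is uniform on the network where edges with $\cc=\infty$ are contracted and edges with $\cc=0$ are deleted. We denote its law by $\PP_\om$.

Link two frozen edges if their midpoints are within distance $4\delta$, and call the resulting components \emph{islands}. Let $m(e)$ be the number of edges of the island within distance $2\delta$ of $e$, or $1$ if there is none.

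Given all the other twigs, $\tau$ belongs to $\om$ with probability at most $w(\tau)$. So $\om$ is dominated by a family of independent twigs. For small $y$ this family is subcritical, and counting lattice animals gives
\begin{equation}\label{tail}
\PP[m(e)\ge n]\le Ce^{-cn}.
\end{equation}
In the independent family, truncating at size $\log^2\delta$ makes the variables $m(e)$ finitely dependent. Hoeffding's inequality and a union bound then show that, with probability tending to one,
\begin{equation}\label{regular}
\max_e m(e)\le\log^2\delta,\qquad \sum_{e\subset B(z,r)}m(e)^4\le C\,(r/\delta)^2\quad\text{for all $z$ and all }r\ge\delta^{1/2}.
\end{equation}
In particular $\g_\delta$ and $\hat\g$ are at uniform distance $o(1)$.

The interaction between twigs has long range, but its total strength is controlled by a theorem of Feder and Mihail \cite{FM}, see also \cite[Chapters 4 and 10]{LP}. For a uniform spanning tree, the law of the other edges given $e\in T$ is stochastically dominated by their law given $e\notin T$. The two sets differ in cardinality by one. Consequently,
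\begin{equation}\label{FM}
\begin{array}{c}\text{when an edge is contracted or deleted, the old and new uniform trees}\\
\text{can be coupled so that they differ in at most one other edge.}\end{array}
\end{equation}

We use this to compare $\om$ with an environment made of independent blocks. Consider the grid of primal lines with spacing $R\delta$. Define $\om^R$ as in Lemma~\ref{twigs}, but with all the grid edges contracted, and forbidding the twigs that would freeze a grid edge. The restrictions of $\om^R$ to the grid squares inside $\Omega_\delta$ are independent, with a common law which does not depend on the domain. Let $D(\om,\om')$ be the total size of the twigs in $\om\triangle\om'$.

\begin{lemma}\label{coupling}
If $y$ is small enough, then for every $R$ and all small $\delta$ there is a coupling with $\E[D(\om,\om^R)]\le C/(R\delta^2)$.
\end{lemma}

\begin{proof}
We use a birth and death dynamics, as in \cite{FFG}, and path coupling \cite{BD}. Let each twig die at rate one, and let a twig $\tau$ compatible with the current state $\om$ be born at rate
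$$b_\tau(\om)=w(\tau)\,\PP_\om[T\text{ carries }\tau].$$
The law of the environment is reversible for this irreducible chain. The law of $\om^R$ is reversible for the analogous chain, with tree measures $\PP^R_\om$ and rates $b^R_\tau$. Run the two chains together. Common twigs die simultaneously, and $\tau$ is born in both at the smaller of the two rates.

Let $(\om,\om')$ be the current state, $D=D(\om,\om')$, and let $g\le C/(R\delta^2)$ be the number of grid edges near $\Omega_\delta$. One passes from $\PP_\om$ to $\PP_{\om\cap\om'}$, then to $\PP_{\om'}$, then to $\PP^R_{\om'}$, by changing the status of at most $4D+g$ edges. By \eqref{FM}, the first and last trees can be coupled to differ in at most $8D+2g$ edges.

A twig $\tau$ contributes to the difference of the birth rates only if it is forbidden by the grid, if it is incompatible with a twig of $\om\triangle\om'$, or if the two trees differ on an edge touching it. Hence
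$$\sum_\tau|\tau|\,\big|b_\tau(\om)-b^R_\tau(\om')\big|\le Cs\,(D+g),\qquad s:=\sup_v\sum_{\tau\ni v}|\tau|\,w(\tau)\le\sum_{n\ge1}n(Cy)^n .$$
Deaths decrease $D$ at rate $D$. For a stationary law of the coupled chain, we get $0\le-\E[D]+Cs(\E[D]+g)$. If $y$ is so small that $Cs\le\frac12$, then $\E[D]\le g$.
\end{proof}

From now on, $x_1$ is such that \eqref{tail}, \eqref{regular} and Lemma~\ref{coupling} hold for $x\ge x_1$, and fewer than half of the corners are missed on average in the bulk. A bounded function of the environment is \emph{local} if it depends only on the twigs meeting a fixed finite set.

\begin{lemma}\label{bulk}
There is a law $\QQ$ on environments in the whole plane with the following properties. It satisfies \eqref{tail}, it is invariant under the symmetries of $\Z^2$, and it is ergodic under translations. For every local $F$ and every square in $\Omega$, the average of the translates of $F(\om)$ over the square converges in probability to $\QQ(F)$.
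\end{lemma}

\begin{proof}
Let $\QQ_R$ be the law of the block environment in the plane, with a uniformly shifted grid. It has the required symmetries. By the law of large numbers, the average of $F$ in $\om^R$ converges to $\QQ_R(F)$. By Lemma~\ref{coupling}, the average in $\om$ differs from it by at most $C_F/R$ in $L^1$. So $\QQ_R(F)$ converges as $R\to\infty$, and the average in $\om$ has the same limit. By \eqref{tail}, these limits define a probability measure $\QQ$.

Let $F_L$ be the average of $F$ over a square of $L\times L$ sites. The same comparison, applied to the local function $|F_L-\QQ(F)|$, gives
$$\QQ|F_L-\QQ(F)|\le\QQ_R|F_L-\QQ(F)|+C_F/R,$$
with $C_F$ independent of $L$. Letting $L$ and then $R$ tend to infinity proves ergodicity.
\end{proof}

\section{Harmonic functions}

Along a subsequence of any sequence $\delta\to0$, the environments can be coupled so that, almost surely, \eqref{regular} holds eventually and the averages of Lemma~\ref{bulk} converge for a prescribed countable family of local functions and squares. \emph{It therefore suffices to prove Theorem~\ref{main} for a deterministic sequence of environments with these properties.} We fix one, and set $\cc=1$ outside $G$.

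Functions $u$ on primal vertices are always constant on the \emph{clusters} formed by edges with $\cc=\infty$. Their energy is $\En(u)=\sum\nabla u(e)^2$, summed over the edges of the network with $\cc(e)=1$. Harmonicity and random walk refer to the contracted network. The walk is killed on $\alpha_\delta$ and reflected at $\beta_\delta$. Every statement below has a dual version, with conductances $1/\cc$ and the two arcs exchanged.

Let $e^*$ be the edge $e$ rotated by $\pi/2$. A primal function $u$ and a dual function $u^*$ are \emph{conjugate} if
$$\nabla u(e)=\nabla u^*(e^*)\ \text{ when }\cc(e)=1,\qquad \nabla u(e)=0\ \text{ when }\cc(e)=\infty,\qquad\nabla u^*(e^*)=0\ \text{ when }\cc(e)=0 .$$
A function harmonic in a simply connected region has a conjugate, which is harmonic for the dual network and has the same energy.

The duals of the deleted edges form finite trees. The contour of such a tree is a closed primal path of edges with $\cc\ne0$, and it provides a \emph{detour} for each deleted edge $e$ of the tree. The detour has at most $Cm(e)$ edges $e'$, all with $m(e')=m(e)$. By the Cauchy--Schwarz inequality, for weights $b(e)\ge0$ supported away from the boundary,
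\begin{equation}\label{detour}
\sum_e b(e)\,|\nabla u(e)|\le C\,\En(u)^{1/2}\Big(\sum_e b(e)^2m(e)^2\Big)^{1/2}.
\end{equation}
Only the energy near the support of $b$ enters here. We will also use the identity
\begin{equation}\label{cacc}
\nabla(\chi u)(e)^2-\nabla u(e)\,\nabla(\chi^2u)(e)=u(v)u(v')\,\nabla\chi(e)^2,\qquad e=vv'.
\end{equation}
If at every cluster either $u$ is harmonic or $\chi u=0$, summing it gives $\En(\chi u)\le\En(\chi)\sup u^2$.

\begin{lemma}\label{circuit}
Let $r\ge\delta^{1/2}$.

(i) There is a function $\chi$, equal to $1$ on $B(z,r)$ and to $0$ outside $B(z,2r)$, with $\En(\chi)\le C$.

(ii) Let $u$ be defined on a subnetwork, with energy $E$ in the annulus $B(z,2r)\setminus B(z,r)$. There is a circuit of edges with $\cc\ne0$ around the annulus such that $\sum|\nabla u(e)|\le C\sqrt E$, the sum running over the edges of the circuit in the subnetwork.
\end{lemma}

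\begin{proof}
For (i), evaluate a $C/r$-Lipschitz cutoff at one point of each cluster. Then $|\nabla\chi(e)|\le Cm(e)\delta/r$, and \eqref{regular} applies. For (ii), take a lattice square around $z$ with half-side uniform in $(1.1r,1.3r)$, and replace its deleted edges by their detours. An edge $e$ is used with probability at most $Cm(e)\delta/r$. By the Cauchy--Schwarz inequality and \eqref{regular}, the expected sum is at most $C\sqrt E$.
\end{proof}

Choosing the best dyadic annulus, we see that if $u$ has energy $E$ in $B(z,R)$, then some circuit between radii $r$ and $R\ge2r$ satisfies
\begin{equation}\label{CL}
\sum|\nabla u(e)|\le C\sqrt{E/\log(R/r)} .
\end{equation}
With the maximum principle, this shows that harmonic functions of bounded energy are asymptotically equicontinuous in the interior.

The next lemma uses Moser's logarithmic estimate \cite{Mos}. Recall two consequences of \eqref{ahlfors}: two points of $\Omega_\delta$ at distance $r$ are joined in $\overline{\Omega_\delta}$ by a curve of diameter at most $Cr$, and a crosscut of diameter $r$ cuts off a piece of diameter at most $Cr$.

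\begin{lemma}\label{hitting}
Let $\delta^{1/2}\le r\le c$. Let $0\le g\le1$ be superharmonic in $B(z,C_0r)$ and equal to $1$ on $\alpha_\delta$. If $g\ge t$ on a connected subgraph of $G\cup\alpha_\delta$ which meets $B(z,r)$ and leaves $B(z,C_0r)$, then $g\ge ct$ on $B(z,r)$. Here $C_0$ is a large constant.
\end{lemma}

\begin{proof}
We may assume $g>0$. Let $\chi$ be a cutoff equal to $1$ on $B(z,2C_1r)$, where $1\ll C_1\ll C_0$. Apply \eqref{cacc} to $g$ and $\chi/g$. Since $\sum\nabla g\,\nabla(\chi^2/g)\ge0$,
$$\sum_{e=vv'}g(v)g(v')\,\nabla(\chi/g)(e)^2\le\En(\chi)\le C .$$
As $(\log s-\log s')^2\le(s-s')^2/(ss')$, the function $\log g$ has bounded energy in $B(z,2C_1r)$. By Lemma~\ref{circuit}, it has bounded variation along a circuit at distance between $C_1r$ and $2C_1r$ from $z$. By \eqref{ahlfors}, one arc of this circuit in $\Omega_\delta$, possibly the whole circuit, separates $B(z,r)$ from the outside of $B(z,C_0r)$. The given subgraph meets this arc, so $g\ge ct$ on the arc. The minimum principle concludes the proof.
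\end{proof}

Iterating gives a Beurling estimate. If a connected subgraph $A$ meets $B(v,r)$ and leaves $B(v,R)$, with $r\ge\delta^{1/2}$, then
\begin{equation}\label{beurling}
\PP\big[\text{the walk from $v$ leaves $B(v,R)$ before hitting }A\cup\alpha_\delta\big]\le C(r/R)^c .
\end{equation}
We also get that, for a large constant $C_2$ and each small fixed $r$,
\begin{equation}\label{escape}
\PP\big[\text{the walk from $v$ hits $\alpha_\delta$ before }B(z,r)\big]\ge c(r)>0\qquad\text{for }v\notin B(z,C_2r).
\end{equation}
Indeed, each vertex is joined to $\alpha_\delta$ by a path along which this probability is at least its value at the vertex. So Lemma~\ref{hitting} propagates a lower bound along a chain of small discs from $\alpha_\delta$ to $v$. By \eqref{ahlfors}, there is such a chain of bounded length outside $B(z,2r)$.

We now show that the Cauchy--Riemann equations hold in the limit. The argument is the method of oscillating test functions \cite{MT}, with correctors controlled as in \cite{BB}.

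\begin{lemma}\label{CR}
There is a real constant $\sigma\ne0$ with the following property. Let $h_\delta,h_\delta^*$ be conjugate in an open set $U\subset\Omega$, with locally bounded energy, and suppose that they converge locally uniformly to $h,h^*$. Then $h+\I h^*/\sigma$ is holomorphic in $U$.
\end{lemma}

\begin{proof}
We first work under $\QQ$, with mesh one. Fix $p\in\C$ and consider the fields
$$\vartheta(vv')=\langle p,v'-v\rangle+\varphi(v')-\varphi(v),$$
with $\varphi$ stationary and square-integrable, which vanish on edges with $\cc=\infty$. One example is $\varphi(v)=\langle p,\bar v-v\rangle$, where $\bar v$ is the barycentre of the cluster of $v$. Minimize the expected energy per site among these fields. By \eqref{detour} and \eqref{tail}, the energy norm controls the $L^1$ norm. So a minimizing sequence converges in $L^1$, to the gradient of a function $X$.

Perturbing $\varphi$ by bounded functions constant on clusters shows that $X$ is harmonic. Its conjugate $X^*$ has a stationary gradient, integrable by the dual version of \eqref{detour}. The mean gradient of $X$ is $p$. That of $X^*$ is linear in $p$, so the symmetries of $\QQ$ force it to be $\sigma\I p$ for a real $\sigma$.

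We claim that, on a square of side $L$ and after subtracting constants,
\begin{equation}\label{sublinear}
\sup|X-\langle p,\cdot\rangle|+\sup|X^*-\langle\sigma\I p,\cdot\rangle|=o(L)\quad\text{in probability}.
\end{equation}
By ergodicity, a stationary integrable gradient of mean zero is an $L^1$-limit of gradients of stationary integrable functions. (Subtract from its primitive the average over a large box centred at the running point.) Hence \eqref{sublinear} holds along each of the boundedly many lines of a grid with spacing $\ep L$. The maximum principle extends it to the grid squares, with an error $C\ep L$. This proves the claim.

If $\sigma$ were zero, \eqref{sublinear} and \eqref{cacc} would show that $X^*$ has energy $o(L^2)$ in a square of side $L$. Then $\nabla X$ would vanish on all edges with $\cc=1$, hence everywhere, which is false for $p\ne0$.

Take $p=1$. Call a square of $L\times L$ sites \emph{good} if it supports a conjugate pair $X,X^*$ for which both suprema in \eqref{sublinear} are at most $\ep L$. This is a local event. For large $L$ its $\QQ$-probability exceeds $1-\ep$, so for small $\delta$ at most a fraction $2\ep$ of the translates in $\Omega_\delta$ are bad.

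For two conjugate pairs, whatever the value of $\cc(e)$,
$$\nabla h_\delta(e)\,\nabla X^*(e^*)=\nabla X(e)\,\nabla h^*_\delta(e^*).$$
Sum this over a good square $Q$, and replace $X$ and $X^*$ by their linear approximations. After summation by parts, the errors appear only along $\partial Q$. Writing $n(e)=|\nabla h_\delta(e)|+|\nabla h_\delta^*(e^*)|$, we obtain
$$\Big|\sum_{e\subset Q\text{ horizontal}}\big(\sigma\nabla h_\delta(e)-\nabla h^*_\delta(e^*)\big)\Big|\le C\ep L\sum_{e\text{ along }\partial Q}n(e).$$
For a bad square, the left side is at most $C\sum_{e\subset Q}n(e)$. Multiply by the value at $Q$ of a smooth function $\psi$ compactly supported in $U$, and average over all translates. This gives
$$\delta\,\Big|\sum_{e\text{ horizontal}}\psi(e)\big(\sigma\nabla h_\delta(e)-\nabla h^*_\delta(e^*)\big)\Big|\le C\delta\sum_e\big(\ep+L\delta+b(e)\big)\,n(e),$$
where $e$ runs over a neighbourhood of the support of $\psi$, and $b(e)$ is the fraction of bad squares among those containing $e$. By \eqref{detour} and \eqref{regular}, the right side is at most $C\ep^{1/4}+o(1)$. Therefore $\sigma\partial_1h=\partial_2h^*$ in the sense of distributions. The choice $p=\I$ gives $\sigma\partial_2h=-\partial_1h^*$.
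\end{proof}

\section{Proof of Theorem~\ref{main}}

\paragraph{The driving process.} Let $\phi_\delta$ map $\Omega_\delta$ conformally onto the upper half-plane $\mathbb H$, sending $a_\delta$ to $0$ and $b_\delta$ to $\infty$. We normalize these maps so that their inverses converge uniformly. Let $g_t$ and $W_t$ be the Loewner maps and the driving function of $\phi_\delta(\hat\g)$. We use the observable of \cite{LSW}.

Fix $t_0$ and $R$, and stop the curve when $t\ge t_0$ or $|W_t|\ge R$. Take $\rho$ much larger than $R+\sqrt{t_0}$, and $\zeta\in\mathbb H$ with $|\zeta|\ge\rho$. Let $d$ be the vertex of $\alpha_\delta$ closest to $\phi_\delta^{-1}(-\rho)$, and $v$ the primal vertex closest to $\phi_\delta^{-1}(\zeta)$. Let $M_n$ be the conditional probability, given the first $n$ steps of $\hat\g$, that the branch of $T$ from $v$ reaches $\alpha_\delta$ between $d$ and $b_\delta$. This is a martingale.

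\begin{lemma}\label{observable}
Uniformly over the possible first $n$ steps before stopping, with $t$ their capacity time,
$$M_n=1-\frac2\pi\,{\rm Re}\arctan\sqrt{P/Q}+o(1),\qquad P=W_t-g_t(-\rho),\quad Q=g_t(\zeta)-W_t .$$
\end{lemma}

\begin{proof}
The first $n$ steps freeze further edges. They attach a primal forest to $\alpha_\delta$ on the left of the curve, and a dual forest to $\beta_\delta$ on its right. By Wilson's algorithm, $M_n=h_\delta(v)$, where $h_\delta$ is harmonic in the remaining network. It equals $1$ on $\alpha_\delta$ between $d$ and $b_\delta$, and $0$ on the rest of $\alpha_\delta$ and on the explored primal forest. Its conjugate $h_\delta^*$ can be taken equal to $0$ on $\beta_\delta$ and on the explored dual forest. Applying \eqref{cacc} to $h_\delta$ or $1-h_\delta$ shows that the energy is bounded outside any neighbourhood of $d$.

Consider any sequence of such pasts. Let $\psi_\delta=\phi_\delta^{-1}\circ g_t^{-1}$, a conformal map from $\mathbb H$ onto the slit domain. Along a subsequence, $\psi_\delta$ converges locally uniformly, $W_t\to W$ and $g_t(-\rho)\to W'<W$.

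We determine the boundary values. Let $\xi\in(W',W)$ and let $r$ be small. By Wolff's lemma \cite[Section 2.2]{Pom}, some half-circle around $\xi$, of radius between $r$ and $\sqrt r$, is mapped by $\psi_\delta$ onto a crosscut $J$ of length at most $\lambda=C|\log r|^{-1/2}$. This crosscut stays away from $d$. By \eqref{CL}, there is a primal circuit around $J$, of diameter at most $2\sqrt\lambda$, along which $h_\delta$ has variation at most $C|\log\lambda|^{-1/2}$ in the remaining network.

One arc of the circuit in the slit domain separates $J$ from $v$. Its diameter is small, so the region it cuts off has small harmonic measure from $v$. Hence both its ends correspond to points of $(W',W)$, and it contains a vertex where $h_\delta=0$. By the maximum principle, $h_\delta\circ\psi_\delta$ is at most $C|\log\lambda|^{-1/2}$ within distance $r$ of $\xi$, for all small $\delta$.

In the same way, $h_\delta\circ\psi_\delta$ is close to $1$ near each $\xi<W'$. Using dual circuits, $h_\delta^*\circ\psi_\delta$ is close to $0$ near each $\xi>W$.

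By \eqref{CL}, both functions converge locally uniformly along a further subsequence, to $h$ and $h^*$ on $\mathbb H$. By Lemma~\ref{CR}, $h+\I h^*/\sigma$ is holomorphic. Since $h^*$ vanishes on $(W,\infty)$, the bounded harmonic function $h$ extends across this ray by even reflection. It equals $0$ on $(W',W)$ and $1$ on $(-\infty,W')$. These conditions determine $h$, and the map $z\mapsto\sqrt{z-W}$ gives the formula.
\end{proof}

Set $F=\arctan\sqrt{P/Q}$. Loewner's equation gives $dP=dW+2\,dt/P$ and $dQ=-dW+2\,dt/Q$. The derivatives of $F$ in the directions $dW$ and $dt$ are
$$F_W=\frac1{2\sqrt{PQ}},\qquad F_{WW}=-\frac{Q-P}{4(PQ)^{3/2}},\qquad F_t=-4F_{WW}.$$
Starting from any step before stopping, run the curve until $|\Delta W|\ge\ep$ or $\Delta t\ge\ep^2$. For small $\delta$, Lemma~\ref{observable} and Taylor's formula give, conditionally on the past,
$${\rm Re}\,F_W\cdot\E[\Delta W]+\tfrac12{\rm Re}\,F_{WW}\cdot\E[(\Delta W)^2-8\Delta t]=O(\ep^3).$$
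For $P=1$, the two coefficients are linearly independent functions of $Q$. So we can choose two points $\zeta=\rho q_1,\rho q_2$ for which this system is uniformly invertible when $\rho$ is large. Therefore
$$\E[\Delta W]=O(\ep^3),\qquad\E[(\Delta W)^2-8\Delta t]=O(\ep^3).$$
These two estimates are the only input of the Skorokhod embedding argument in \cite[proof of Theorem 3.7]{LSW}. We conclude that \emph{$W$ converges in law, locally uniformly, to $\sqrt8$ times a Brownian motion}.

\paragraph{Tightness of the curves.} It remains to exclude long thin excursions. We adapt the arguments of Schramm \cite{Sch}. A point $z\in\Omega$ is identified with the closest corner, and with the primal or dual vertex of that corner. For a finite set $Z\subset\Omega$, let $T_Z$ be the union of $\alpha_\delta$ and of the branches of $T$ from $Z$.

\begin{lemma}\label{finite}
For every $\ep>0$ there is $M$ with the following property. Fix a disc $B(z,r)$ and a finite $(r/M)$-net $Z$ of $B(z,2r)\cap\Omega$. For small $\delta$, with probability at least $1-\ep$, all the branches from $B(z,r)$ to $T_Z$ have diameter at most $\ep r$.
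\end{lemma}

\begin{proof}
Continue Wilson's algorithm from nets $Z_j$ of mesh $r_j=2^{-j}r/M$ in the discs $B(z,(1+2^{-j/2})r)$, for $j\ge1$. When $r_j$ reaches $\delta^{1/2}$, finish with all the remaining vertices of $B(z,r)$.

Until it has moved a distance $d_j=(M2^j)^{-1/2}r$, a walk started from $Z_j$ stays within distance $r_{j-1}$ of the tree already built. By Lemma~\ref{hitting}, it hits this tree with probability at least $c$ during each displacement of size $Cr_{j-1}$. So it moves a distance $d_j$ with probability at most $C\exp(-c\sqrt{M2^j})$. There are at most $CM^24^j$ such walks, and at most $C\delta^{-2}$ in the last round. For large $M$, the total probability is less than $\ep$ and $2\sum d_j\le\ep r$.
\end{proof}

\begin{lemma}\label{simple}
For fixed $Z$, the branches of $T_Z$ are tight as curves. In any subsequential limit, each branch is simple, meets $\alpha$ and the previous branches only at its end, and contains no subarc of $\beta$.
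\end{lemma}

\begin{proof}
A branch is the loop-erasure of a walk $Y$ killed on the current tree $A$. Take $B=B(z,r)$ and $B'=B(z,C_2r)$ with $r$ small. Let $s_1<t_1<s_2<\dots$ be the successive times at which $Y$ enters $B$ and leaves $B'$. By \eqref{escape}, their number is tight. Covering $\Omega$ by finitely many discs $B$, for each $r$, proves tightness.

By \eqref{beurling}, once $Y$ is within distance $\lambda$ of $A$, it is killed before moving a distance $\sqrt\lambda$, except with probability $C\lambda^c$. So the limit meets the previous tree only at its end.

Suppose that the branch has two points $p_1,p_2\in B$ within distance $\lambda$, and leaves $B'$ between them. The last visit of $Y$ to $p_2$ occurs in some interval $[s_j,t_j]$. The portion of the branch in $B'$ containing $p_1$ is then already part of the loop-erasure at time $s_j$, and it is never visited again. At time $s_j$ there are at most $j$ portions in $B'$ that meet $B$.

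For each such portion, consider the first time after $s_j$ at which $Y$ is in $B$ and within distance $\lambda$ of it. By \eqref{beurling}, with high probability $Y$ then hits either the portion or $A$ before moving a distance $\sqrt\lambda$. In the first case, the portion is not the one containing $p_1$. In the second case, if it is that portion, then the branch passes within $2\sqrt\lambda$ of $A$ and afterwards moves a distance $r$, which is unlikely by the previous paragraph. The probability of the event therefore tends to $0$ with $\lambda$, and the limit is simple.

Finally, fix a subarc of $\beta$ and a point of $\Omega$ very close to its middle. By the dual version of \eqref{beurling}, with probability close to one the dual branch from this point reaches $\beta_\delta$ within a small disc. A primal branch cannot cross it, so it cannot converge to a curve containing the subarc.
\end{proof}

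\begin{lemma}\label{pieces}
Along a subsequence, $\hat\g$ converges in law to a curve $\Gamma$. Each fixed point of $\Omega$ is almost surely visited at most once by $\Gamma$. There is a countable set $\mathcal Z\subset\Omega$ such that, almost surely, every nonconstant piece of $\Gamma$ visits $\mathcal Z$.
\end{lemma}

\begin{proof}
Fix $\ep>0$. By Lemma~\ref{finite}, there is a finite $Z$ such that, with probability at least $1-\ep$, all the branches off $T_Z$ have diameter at most $\ep$. By Lemma~\ref{simple}, we may assume that $T_Z$ converges almost surely to a tree $\mathcal T$ made of finitely many simple arcs. Cut $\mathcal T$ into finitely many arcs of diameter at most $\ep$ without interior branching points. Each has two sides, or one if it is part of $\alpha$.

Each arc has an interior point outside $\beta$. Near this point, on a prescribed side, there are rational points of $\Omega\setminus\mathcal T$. By \eqref{beurling}, the walk from such a point hits $T_Z$ within a small disc, hence on the prescribed side of the corresponding discrete arc, with probability as close to one as we wish. So there is a deterministic finite set $Z'$ such that, with probability at least $1-\ep$ for small $\delta$, every side of every arc receives the branch of a point of $Z'$.

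The curve $\hat\g$ follows the contour of $T_Z$, making excursions around the other branches. Hence, with probability at least $1-2\ep$, every piece of $\hat\g$ of diameter at least $10\ep$ runs along a whole side of one of the arcs, and visits $Z'$. There are at most $|Z'|$ disjoint such pieces. Taking $\ep\to0$ along a diagonal subsequence gives tightness and the set $\mathcal Z$.

Now fix $z\in\Omega$ and $\ep>0$, and let $r$ be very small. Start Wilson's algorithm with $z$, then with the net of Lemma~\ref{finite} in $B(z,2r)$. By \eqref{beurling}, with high probability these boundedly many branches join the first one inside $B(z,\sqrt r)$. By Lemma~\ref{simple}, the first branch is unlikely to return there after leaving $B(z,\ep)$. So with high probability all the primal vertices of $B(z,r)$ are connected by $T$ inside $B(z,\ep)$. The same holds for $T^*$.

The piece of $\hat\g$ between two corners is enclosed by the primal and dual paths between them. Thus all the visits to $B(z,r/2)$ occur in one piece of diameter at most $3\ep$. In the limit, $z$ is visited at most once.
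\end{proof}

We use the following properties of SLE(8) \cite{LSW,RS}. It is generated by a continuous curve $\eta$, with hulls $\eta[0,t]$. This curve fills the domain, avoids $b$ at finite times, and tends to $b$.

\begin{proof}[Theorem \ref{main}]
Consider a joint subsequential limit of $\hat\g$ and $W$, realized almost surely. Let $\eta$ be the SLE(8) driven by the limit of $W$. Parametrize $\Gamma$ by $[0,1]$ without intervals of constancy, and let $s_0$ be its first visit to $b$. For $s<s_0$, Carath\'eodory convergence shows that the hull generated by $\Gamma[0,s]$ is $\eta[0,t(s)]$, for a continuous nondecreasing function $t$.

A component of $\Omega\setminus\Gamma[0,s]$ contained in the hull would have been swallowed at a single capacity time. This is impossible, since $\eta$ is continuous. So $\Gamma[0,s]$ and $\eta[0,t(s)]$ coincide in $\Omega$.

Let $s<s'<s_0$. By Lemma~\ref{pieces}, $\Gamma$ visits during $(s,s')$ a point of $\mathcal Z$ which is not in $\Gamma[0,s]$. This point belongs to $\eta[t(s),t(s')]$. Letting $s'$ decrease to $s$ gives $\Gamma(s)=\eta(t(s))$. As $s$ increases to $s_0$, this forces $t(s)\to\infty$. Hence $\Gamma[0,s_0]$ contains all of $\mathcal Z$, and Lemma~\ref{pieces} gives $s_0=1$. So $\Gamma$ is a reparametrization of $\eta$. Since $\g_\delta$ and $\hat\g$ are at distance $o(1)$, the first statement follows.

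Let $\theta$ be the mean number of corners per unit square, under $\QQ$, which do not belong to a twig. By Lemma~\ref{bulk}, the vertices of $\g_\delta$, each with mass $\delta^2/\theta$, converge to the Lebesgue measure on $\Omega$. (The boundary has area zero by \eqref{ahlfors}.) Thus the mass of the part of $\g_\delta$ converging to $\Gamma[0,s]$ is asymptotically at most the area of $\Gamma[0,s]$, and likewise for $\Gamma[s,1]$. By Lemma~\ref{pieces} and Fubini's theorem, these two areas add up to that of $\Omega$. So both bounds are equalities. As the area of $\Gamma[0,s]$ is continuous and strictly increasing in $s$, the second statement follows.
\end{proof}

\section{Conjectures}

The assumption that $x$ is large was used only in Section 2. Sections 3 and 4 apply to any environment with small islands and an ergodic, symmetric bulk law. We expect the conclusion to persist down to the critical point.

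\begin{conjecture}
Theorem~\ref{main} holds for every $x>x_c$, and $\theta(x)$ tends to $0$ as $x$ decreases to $x_c$.
\end{conjecture}

The main missing ingredient is a substitute for Lemma~\ref{coupling}. One has to rule out the coexistence of several bulk laws, which could break the rotational symmetry of the lattice. On the hexagonal lattice there is a further difficulty: the Hamiltonian walks are not in bijection with spanning trees, so even the limit $x\to\infty$ provides no starting point.

Our proof identifies the curve without computing the partition function $Z_\delta(a,b)=\sum_\g x^{\ell(\g)}$. The boundary exponent of SLE(8) is $-1/8$, which suggests the following counterpart of the conjecture of \cite{DCS} on the parafermionic observable.

\begin{conjecture}
Let $x>x_c$, and let $b,b'$ lie in a horizontal segment of $\partial\Omega$. Assume that the two discrete domains differ only in the position of the endpoint along this segment. There is an explicit lattice factor $\Lambda_\delta$, accounting for the row of corners gained or lost between $b$ and $b'$, such that
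$$\lim_{\delta\to0}\ \Lambda_\delta\,\frac{Z_\delta(a,b)}{Z_\delta(a,b')}=\left|\frac{\phi'(b)}{\phi'(b')}\right|^{-1/8},$$
where $\phi$ maps $\Omega$ conformally onto the upper half-plane and sends $a$ to $\infty$.
\end{conjecture}

Proving this would require a quantitative form of Lemma~\ref{CR}.

\end{document}
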